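\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\title[Exceptional Phases in Any Dimension]{Logarithmic Quantum Dynamics and Absence of Eigenvalues for Quasiperiodic Schr\"odinger Operators in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

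\begin{abstract}
On $\Z$, localization for quasiperiodic Schr\"odinger operators is known to break down at exceptional phases, by arguments that use a reflection symmetry and the Wronskian. We show that it breaks down on $\Z^d$ for every $d$, with no symmetry. For every $C^2$ potential with a unique nondegenerate maximum, every Diophantine frequency and large coupling, the phase supremum of the $p$-th position moment is at least $c(\ln t)^p$ along a sequence of times, and dynamical localization fails for a generic phase. A generic analytic potential on a torus of dimension at least two has no eigenvalues at all for a generic phase. On $\Z^2$ this holds for almost every potential, which gives purely singular continuous spectrum inside the localized regime of Bourgain, Goldstein and Schlag. The Wronskian is replaced by positivity at the spectral edge and by a unique continuation principle based on transcendence degree.
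\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the failure of localization at exceptional phases, on lattices of arbitrary dimension. Let $v\in C(\T^b,\R)$, let $\theta\in\T^b$, and let $A$ be a real $b\times d$ matrix of frequencies. On $\ell^2(\Z^d)$ define
\begin{equation}\label{H}
[H_{v,A,\theta}\psi](n)=[\Delta\psi](n)+v(\theta+An)\psi(n),\qquad [\Delta\psi](n)=\sum_{|m-n|=1}\psi(m),
\end{equation}
where $|n|=|n_1|+\dots+|n_d|$. Transport from the origin is described by the moments
\begin{equation*}
\langle|X_\theta|^p\rangle(t)=\sum_{n\in\Z^d}|n|^p|\langle\delta_n,e^{-itH_{v,A,\theta}}\delta_0\rangle|^2,\qquad p>0,
\end{equation*}
and by their Abel averages
\begin{equation*}
\langle|\widetilde X_\theta|^p\rangle(T)=\frac2T\int_0^\infty e^{-2t/T}\langle|X_\theta|^p\rangle(t)\,\mathrm{d}t.
\end{equation*}
Anderson localization means pure point spectrum with exponentially decaying eigenfunctions. Dynamical localization means that every moment is bounded in time.

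\subsection{From $\Z$ to $\Z^d$}
At large coupling, localization on $\Z^d$ is known in many settings \cite{CD,BGS,B,JLS,GYZ}. Each of these theorems discards some phases or some frequencies. The estimates available for all phases are weaker. In several large coupling regimes, Shamis and Sodin \cite{SS} and Liu \cite{L} proved that
\begin{equation}\label{upper}
\sup_{\theta}\langle|X_\theta|^p\rangle(t)\le(\ln t)^{Cp}\qquad\text{for large }t.
\end{equation}

For $d=1$ the exceptional phases are known to be real. Jitomirskaya and Simon \cite{JS} proved that an even potential has no eigenvalues for a dense $G_\delta$ set of phases. Jitomirskaya and Liu \cite{JL} found the sharp arithmetic threshold for the almost Mathieu operator. Recently Liu and Wang \cite{LW} proved the lower bound $c(\ln t)^p$ along a sequence of times, for $d=b=1$ and even potentials whose eigenfunctions obey a two-center estimate that they call reflective SULE. They verified this estimate for the supercritical almost Mathieu operator with Diophantine frequency.

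These proofs have two inputs. Evenness produces two distant wells with the same energy, and the Wronskian shows that a particle tunnels between them. For $d\ge2$ the second input is missing. Eigenvalues may be multiple, and the tunneling amplitude is a sum over many paths with terms of both signs, so it may vanish. Apart from models that reduce to one dimension, we know of no earlier result that exhibits an exceptional phase on $\Z^d$ for a smooth potential and a Diophantine frequency. The closest results use near periodicity instead: Gordon and Nemirovski \cite{GN} exclude eigenvalues for Liouville frequencies, and Han and Yang \cite{HY} do so for $C^0$-generic potentials under conditions on the frequency.

\subsection{Logarithmic quantum dynamics}
We write $A\in\mathrm{DC}$ if there are $\gamma,\tau>0$ with
\begin{equation}\label{DC}
\|An\|\ge\gamma|n|^{-\tau}\qquad\text{for all }n\in\Z^d\setminus\{0\},
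\end{equation}
where $\|\cdot\|$ is the distance to $0$ in $\T^b$. Put $C_v=1+\max v-\min v$.

\begin{theorem}\label{logthm}
Let $d,b\ge1$ and $A\in\mathrm{DC}$. Suppose that $v\in C^2(\T^b,\R)$ attains its maximum, or its minimum, at exactly one point, and that the Hessian there is nondegenerate. Then there is $\lambda_0$ such that for every $\lambda>\lambda_0$ one can find phases $\theta_j$, sites $n_j$ and times $t_j\to\infty$ with
\begin{equation}\label{transfer}
|n_j|\ge\frac{\ln t_j}{\ln(C_v\lambda)},\qquad|\langle\delta_{n_j},e^{-it_jH_{\lambda v,A,\theta_j}}\delta_0\rangle|^2\ge\frac9{10}.
\end{equation}
For every $p>0$, the moments of $H_{\lambda v,A,\theta_j}$ satisfy
\begin{equation}\label{logbound}
\min\big\{\langle|X_{\theta_j}|^p\rangle(t_j),\,\langle|\widetilde X_{\theta_j}|^p\rangle(t_j)\big\}\ge\frac13\bigg(\frac{\ln t_j}{\ln(C_v\lambda)}\bigg)^p.
\end{equation}
\end{theorem}

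The hypothesis on $v$ is open and dense, and nothing is assumed about symmetry or about eigenfunctions. Thus the logarithmic scale in \eqref{upper} is sharp in every dimension, and $C\ge1$. Almost the same growth occurs at a fixed generic phase.

\begin{theorem}\label{genericthm}
In the setting of Theorem~\ref{logthm}, let $\lambda>\lambda_0$ and let $A\Z^d$ be dense in $\T^b$. Let $\varphi$ be any positive function with $\varphi(t)\to\infty$. Then there is a dense $G_\delta$ set of phases $\theta$ for which, for every $p>0$,
\begin{equation*}
\limsup_{t\to\infty}\frac{\varphi(t)\langle|X_\theta|^p\rangle(t)}{(\ln t)^p}=\limsup_{T\to\infty}\frac{\varphi(T)\langle|\widetilde X_\theta|^p\rangle(T)}{(\ln T)^p}=\infty.
\end{equation*}
In particular, dynamical localization fails for a generic phase.
\end{theorem}

\subsection{Absence of eigenvalues}
Our next result is a version of the Jitomirskaya--Simon theorem on $\Z^d$. It holds at every coupling and needs no arithmetic condition.

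\begin{definition}
A probability measure $\mathbb{P}$ on $C^1(\T^b,\R)$ is \emph{nondegenerate} if the real Fourier coefficients are independent and each of them has a density.
\end{definition}

One example is the law of $v_0+\kappa\sum_ke^{-|k|}(a_k\cos2\pi k\cdot\theta+a_k'\sin2\pi k\cdot\theta)$, where $v_0$ is any analytic function, $\kappa>0$, and the $a_k,a_k'$ are independent and uniform on $[-1,1]$.

\begin{theorem}\label{noeig}
Let $d,b\ge2$, and let $n\mapsto An\in\T^b$ be injective with dense range. Consider the property
\begin{equation}\label{JSprop}
H_{v,A,\theta}\text{ has no eigenvalues for a dense $G_\delta$ set of }\theta\in\T^b.
\end{equation}
\begin{enumerate}
\item Let $\mathcal{B}$ be a separable Banach space that is continuously and densely embedded in $C(\T^b,\R)$. Then \eqref{JSprop} holds for a dense $G_\delta$ set of $v\in\mathcal{B}$.
\item If $d=2$ and $\mathbb{P}$ is nondegenerate, then \eqref{JSprop} holds for $\mathbb{P}$-almost every $v$.
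\end{enumerate}
\end{theorem}

For $\mathcal{B}$ one may take $C^k$, or the functions that are analytic in a given strip and continuous on its closure. So for $d,b\ge2$ and a fixed frequency, no localization theorem can hold for all phases on an open set of analytic potentials, however large the coupling.

As an application we treat the model of Bourgain, Goldstein and Schlag \cite{BGS}, in which $d=b=2$ and $A=\operatorname{diag}(\alpha_1,\alpha_2)$.

\begin{theorem}\label{BGSthm}
Let $\mathbb{P}$ be nondegenerate and concentrated on real analytic functions on $\T^2$. For $\mathbb{P}$-almost every $v$ and every $\kappa>0$ there is $\lambda_0$ with the following property. For almost every $\lambda>\lambda_0$ and all $(\alpha_1,\alpha_2)\in\T^2$ outside a set of measure less than $\kappa$, the operator $H_{\lambda v,A,\theta}$ has Anderson localization for a dense set of phases, and purely singular continuous spectrum for a dense $G_\delta$ set of phases.
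\end{theorem}

\begin{remark}
We do not prove \eqref{JSprop} for a prescribed potential or for $b=1$, and we prove the almost sure statement only for $d=2$. We also do not improve the upper bound \eqref{upper}.
\end{remark}

\subsection{Idea of the proof}
For Theorem~\ref{logthm} we work at the top of the spectrum, where every path contributes to the tunneling amplitude with the same sign. Positivity is a classical source of lower bounds on eigenvalue splittings \cite{KS}. The difficulty here is that any two wells are surrounded by higher ones, which destroy positivity. In Section~\ref{sec2} we show that the energy of a well is nearly a quadratic function of its phase. This is a multiscale analysis in the manner of \cite{FSW}; see \cite{GSV} for the spectral edge with several frequencies on $\Z$. In Section~\ref{sec3} the parallelogram law selects two wells at distance $R$ with no higher well within distance $(1+\sigma)R$ of either. This margin is enough for the tunneling to finish before the rest of the lattice is felt.

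Theorem~\ref{noeig} concerns all energies, so positivity is not available. If it fails, some eigenfunction stays close to a fixed vector for a large set of potentials and an open set of phases. Since $b\ge2$, translates of this eigenfunction can be brought to the same energy. We show in Section~\ref{sec5} that they can survive such a crossing only if their supports are disjoint. The last step of this argument is borrowed from the rank one theory of Gordon \cite{G} and of del Rio, Makarov and Simon \cite{DMS}.

Disjoint supports can occur on a lattice, because unique continuation fails there. We restore it in Section~\ref{sec4}. Zeros of a solution force algebraic relations among the values of the potential. If there are only boundedly many relations, then the support of every nonzero solution has density at least $c_d>0$, where $c_d$ does not depend on their number. Hence a crossing of more than $1/c_d$ eigenvalues is impossible. On $\Z^2$ a crossing of two is already impossible, and this gives the almost sure statement.

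\section{Estimate of Green's functions}\label{sec2}
In this section and the next we work under the hypotheses of Theorem~\ref{logthm}. Conjugation by $(-1)^{|n|}$ turns $\Delta+\lambda v$ into $-(\Delta-\lambda v)$, so $v$ and $-v$ have the same transition probabilities. We may therefore assume that the extremum is a maximum, and that it is $v(0)=0$. We give $\R^b$ the Euclidean structure $\|\theta\|^2=-\frac12\theta\cdot v''(0)\theta$ and use the induced distance on $\T^b$. This only changes $\gamma$ in \eqref{DC}. Set
\begin{equation*}
\eps=\lambda^{-1},\qquad H=\eps\Delta+V,\q{}quad V(x)=v(\theta+Ax),
\end{equation*}
so that $H_{\lambda v,A,\theta}=\lambda H$. Fix $\sigma\in(0,\frac12)$ so small that
\begin{equation}\label{sigma}
2(1+\sigma)^{-2\tau-2}+2\cdot9^{-\tau-1}-1\ge(1+3\sigma)^2.
\end{equation}
We take $\eps$ small depending on $v,\gamma,\tau,d$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\eps\to0$, uniformly in all other variables. The scales are
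\begin{gather*}
r_0=\eps^{\sigma/10},\qquad r_{k+1}=r_k^2,\qquad\ell_k=\lfloor r_k^{-1/(2\tau)}\rfloor,\qquad B_k=\{x:0<|x|\le\ell_k\},\\
\mu=\ln(r_0^3/\eps),\qquad\mu_k=\mu+2^{-k}.
\end{gather*}
Note that $\eps\le r_0^{20}$ and $\eps e^{\mu_k}\le3r_0^3$.

\subsection{Positivity}
For finite $\Lambda\subset\Z^d$ let $H_\Lambda$ be the restriction of $H$ to $\Lambda$. We write $E>H_\Lambda$ if $E$ exceeds its largest eigenvalue. In that case $G_\Lambda=(E-H_\Lambda)^{-1}$, extended by zero outside $\Lambda$. For $x\notin\Lambda$ put
\begin{equation*}
u_{\Lambda,x}=\delta_x+\eps G_\Lambda\Delta\delta_x,\qquad D_\Lambda(x)=E-V(x)-\eps^2\langle\Delta\delta_x,G_\Lambda\Delta\delta_x\rangle.
\end{equation*}
Then $\partial_ED_\Lambda(x)=\|u_{\Lambda,x}\|^2$. We measure matrices in the submultiplicative norms
\begin{equation*}
\|G\|_\nu=\sup_x\sum_y|G(x,y)|e^{\nu|x-y|}.
\end{equation*}

\begin{lemma}\label{basic}
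Let $E>H_\Lambda$ and $x\notin\Lambda$.
\begin{enumerate}
\item We have $E>V$ on $\Lambda$, and $G_\Lambda(y,y')$ is the sum of $\eps^k\prod_{i=0}^k(E-V(y_i))^{-1}$ over all nearest neighbor paths $y=y_0,\dots,y_k=y'$ in $\Lambda$. In particular, the entries of $G_\Lambda$ are nonnegative and increase with $\Lambda$.
\item If $D_\Lambda(x)>0$, then $E>H_{\Lambda\cup\{x\}}$ and $G_{\Lambda\cup\{x\}}\delta_x=u_{\Lambda,x}/D_\Lambda(x)$.
\item If $x+B_j\subset\Lambda$ and $\|G_\Lambda\|_\mu\le N$ with $N\ge1$, then $D_\Lambda(x)-D_{x+B_j}(x)$ and its derivatives in $(E,\theta)$ up to order two are bounded by $CN^4e^{-\mu\ell_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The symmetric matrix $\eps(E-V)^{-1/2}\Delta(E-V)^{-1/2}$ on $\Lambda$ has nonnegative entries and largest eigenvalue less than $1$. So its norm is less than $1$, and the Neumann series gives (1). Part (2) is the Schur complement formula.

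For (3), the resolvent identity gives $G_\Lambda-G_{x+B_j}=G_{x+B_j}\Gamma G_\Lambda$ on the rows in $x+B_j$, where $\Gamma$ consists of the hopping terms that leave $x+B_j$. These terms are at distance at least $\ell_j-1$ from the neighbors of $x$, and $\eps e^\mu\le1$. Each derivative inserts a bounded diagonal matrix and at most one more resolvent. By (1), all the resolvents have $\|\cdot\|_\mu\le N$.
\end{proof}

\subsection{Induction on scales}
Let $D_k(E,\theta)=D_{B_k}(0)$ for $k\ge0$. Let $D_{-1}(E,\theta)=E-v(\theta)$ and $(E_{-1},\xi_{-1})=(0,0)$. We prove by induction the following statement $(\mathrm{P}_k)$, $k\ge0$, about the region
\begin{equation*}
\Omega_k=\{(E,\theta):E\ge E_{k-1}-2r_k^2,\ \|\theta-\xi_{k-1}\|\le2r_k\}.
\end{equation*}
\begin{enumerate}
\item[(a)] On $\Omega_k$ we have $E>H_{B_k}$ and $\|G_{B_k}\|_{\mu_k}\le r_k^{-5}$.
\item[(b)] $\|D_k-D_{k-1}\|_{C^2(\Omega_k)}\le r_k^{11}$.
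\item[(c)] $D_k$ and $\nabla_\theta D_k$ vanish at a point $(E_k,\xi_k)$ with $|E_k-E_{k-1}|+\|\xi_k-\xi_{k-1}\|\le r_k^{10}$.
\end{enumerate}
If $(\mathrm{P}_0),\dots,(\mathrm{P}_k)$ hold, then $\Omega_0\supset\dots\supset\Omega_{k+1}$ and $\|D_k-D_{-1}\|_{C^2(\Omega_k)}\le2r_0^{11}$. Hence $\partial_ED_k=1+o(1)$ and $\nabla_\theta^2D_k=2I+o(1)$ on $\Omega_k$, and so
\begin{equation}\label{quad}
D_k(E,\theta)=(1+o(1))(E-E_k)+(1+o(1))\|\theta-\xi_k\|^2\qquad\text{on }\Omega_k.
\end{equation}

\begin{lemma}\label{patch}
Let $k\ge0$ and assume $(\mathrm{P}_j)$ for $0\le j<k$. Let $(\bar E,\bar\xi)$ satisfy $|\bar E-E_j|+\|\bar\xi-\xi_j\|\le2r_{j+1}^{10}$ for $-1\le j<k$, and let $r_k\le r\le2r_0$. Suppose that
\begin{equation*}
E\ge\bar E-(1-\sigma)r^2\qquad\text{and}\qquad\|\theta+Ax-\bar\xi\|\ge r\ \text{ for all }x\in\Lambda.
\end{equation*}
Then $E>H_\Lambda$ and $\|G_\Lambda\|_{\mu_k}\le r_k^{-5}$.
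\end{lemma}

\begin{proof}
For each $x\in\Lambda$ we find a set $\Lambda_x$ with $x\in\Lambda_x\subset\Lambda$ and $E>H_{\Lambda_x}$, such that
\begin{equation}\label{local}
\sum_yG_{\Lambda_x}(x,y)e^{\mu_k|x-y|}\le\frac12r_k^{-5},\qquad
\eps\sum_{\substack{y\in\Lambda_x,\ y'\in\Lambda\setminus\Lambda_x\\|y-y'|=1}}G_{\Lambda_x}(x,y)e^{\mu_k|x-y'|}\le\frac12.
\end{equation}
Put $\rho=\|\theta+Ax-\bar\xi\|\ge r$.

Suppose that $\rho\ge r_0$. The minimum of $-v$ outside the ball of radius $h$ about $0$ is asymptotic to $h^2$ as $h\to0$. Taking $h=\max(r,r_0)-2r_0^{10}$ gives $E-V(x)\ge\sigma r_0^2/2$. Since $\eps e^{\mu_k}\le3r_0^3$, the set $\Lambda_x=\{x\}$ satisfies \eqref{local}.

Otherwise $r_{j+1}\le\rho<r_j$ for some $0\le j<k$. Then $(E,\theta+Ax)\in\Omega_j$, and \eqref{quad} gives $D_j(E,\theta+Ax)\ge\sigma\rho^2/2$. Take $\Lambda_x=\{y\in\Lambda:|y-x|\le\ell_j\}$. By (a) and Lemma~\ref{basic}(1),(2), we have $E>H_{\Lambda_x}$ and
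\begin{equation*}
\sum_yG_{\Lambda_x}(x,y)e^{\mu_j|x-y|}\le\frac{2}{\sigma r_{j+1}^2}\big(1+2d\eps e^{\mu_j}r_j^{-5}\big)\le\frac12r_{j+1}^{-5}.
\end{equation*}
This implies the first bound in \eqref{local}. The second sum involves only $|y-x|=\ell_j$, and $\mu_j-\mu_k\ge2^{-j-1}$. So it is at most $\exp(-2^{-j-1}\ell_j)r_{j+1}^{-5}\le\frac12$.

If $E>H_\Lambda$, the resolvent identity and \eqref{local} give $\|G_\Lambda\|_{\mu_k}\le\frac12r_k^{-5}+\frac12\|G_\Lambda\|_{\mu_k}$, which is the claimed bound. The hypotheses persist when $E$ is increased, while $G_\Lambda$ blows up as $E$ decreases to the largest eigenvalue of $H_\Lambda$. Hence this eigenvalue is less than $\bar E-(1-\sigma)r^2$.
\end{proof}

\begin{lemma}
$(\mathrm{P}_k)$ holds for every $k\ge0$.
\end{lemma}

\begin{proof}
Assume $(\mathrm{P}_j)$ for $j<k$. For $(E,\theta)\in\Omega_k$ and $x\in B_k$, \eqref{DC} gives
\begin{equation*}
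\|\theta+Ax-\xi_{k-1}\|\ge\gamma r_k^{1/2}-2r_k\ge2r_k.
\end{equation*}
Lemma~\ref{patch} with $(\bar E,\bar\xi)=(E_{k-1},\xi_{k-1})$ and $r=2r_k$ proves (a).

For $k=0$, the norm in (b) is at most $C\eps^2r_0^{-15}$. For $k\ge1$ it is at most $Cr_k^{-20}e^{-\mu\ell_{k-1}}$, by Lemma~\ref{basic}(3). Both are less than $r_k^{11}$.

By (b), the map $\Phi=(D_k,\frac12\nabla_\theta D_k)$ has derivative $I+o(1)$ on $\Omega_k$, and $|\Phi(E_{k-1},\xi_{k-1})|\le Cr_k^{11}$. So $\mathrm{id}-\Phi$ is a contraction of the ball of radius $r_k^{10}$ about $(E_{k-1},\xi_{k-1})$. Its fixed point satisfies (c).
\end{proof}

Let $(E_*,\theta_*)=\lim_k(E_k,\xi_k)$.

\begin{proposition}\label{edge}
Let $0<r\le r_0$ and $E_*-(1-\sigma)r^2\le E\le E_*$. Suppose that $\|\theta+Ay-\theta_*\|\ge r$ for all $y\in\Lambda$. Then $E>H_\Lambda$ and $\|G_\Lambda\|_\mu\le r^{-10}$. If moreover $x\notin\Lambda$ satisfies $\|\theta+Ax-\theta_*\|\le r$, and $\Lambda$ contains every $y$ with $0<|y-x|\le r^{-1/(2\tau)}$, then
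\begin{equation*}
D_\Lambda(x)=E-E_*+\|\theta+Ax-\theta_*\|^2+o(1)r^2,\qquad\|u_{\Lambda,x}\|^2=1+o(1).
\end{equation*}
\end{proposition}

\begin{proof}
Choose $j$ with $r_{j+1}\le r\le r_j$. The first assertion is Lemma~\ref{patch} with $k=j+1$ and $(\bar E,\bar\xi)=(E_*,\theta_*)$. For the second, $(E,\theta+Ax)\in\Omega_j$ and $x+B_j\subset\Lambda$. By Lemma~\ref{basic}(3), the difference $D_\Lambda(x)-D_j(E,\theta+Ax)$ and its $E$-derivative are bounded by $Cr^{-40}e^{-\mu\ell_j}\le r^3$. Now use \eqref{quad}, $\partial_ED_j=1+o(1)$, and $|E_*-E_j|+\|\theta_*-\xi_j\|\le2r^{10}$.
\end{proof}

\section{Lower bound for tunneling}\label{sec3}

\subsection{Choice of two wells}

\begin{lemma}\label{return}
There is a sequence of $n\in\Z^d\setminus\{0\}$ with $\|An\|\to0$ such that
\begin{equation}\label{best}
\|Am\|\ge\|An\|\min\big\{1,(|n|/|m|)^{\tau+1}\big\}\qquad\text{for all }m\neq0.
\end{equation}
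\end{lemma}

\begin{proof}
For $L\ge1$, \eqref{DC} shows that $\|Am\|(1+|m|/L)^{\tau+1}$ attains its minimum over $m\neq0$ at some $n=n_L$. This $n$ satisfies \eqref{best}, because $(L+|n|)/(L+|m|)\ge\min\{1,|n|/|m|\}$. Also $\limsup_{L\to\infty}\|An_L\|\le\inf_{m\neq0}\|Am\|$, and the infimum is $0$ since $\T^b$ is compact.
\end{proof}

Fix $n$ far out in this sequence. Let $\beta\in\R^b$ be the shortest lift of $An$, and put
\begin{gather*}
R=|n|,\qquad\rho=\|\beta\|/2,\\
\Lambda'=\{x:\min(|x|,|x-n|)\le(1+\sigma)R\},\qquad\Lambda=\Lambda'\setminus\{0,n\}.
\end{gather*}

\begin{lemma}\label{resonance}
There are $E\le E_*$ and $\theta$ with $\|\theta-\theta_*\|\le\|An\|$ such that $E>H_\Lambda$, $\|G_\Lambda\|_\mu\le CR^{10\tau}$, and
\begin{equation*}
D_\Lambda(x)=0,\qquad\|u_{\Lambda,x}\|^2=1+o(1)\qquad\text{for }x\in\{0,n\}.
\end{equation*}
\end{lemma}

\begin{proof}
We claim that $\|Am-\beta/2\|\ge(1+3\sigma)\rho$ for every $m\in\Lambda$. By the symmetry $m\mapsto n-m$ we may assume $|m|\le(1+\sigma)R$, and then $|m-n|\le3R$. Let $y$ be a lift of $Am$ nearest to $\beta/2$. The parallelogram law and \eqref{best}, applied to $m$ and to $m-n$, give
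\begin{equation*}
2\|y-\beta/2\|^2+2\rho^2=\|y\|^2+\|y-\beta\|^2\ge4\rho^2\big((1+\sigma)^{-2\tau-2}+9^{-\tau-1}\big).
\end{equation*}
The claim now follows from \eqref{sigma}.

For $(s,s')\in[-\sigma,\sigma]^2$ set
\begin{equation*}
\theta=\theta_*-(1+s)\beta/2,\qquad E=E_*-(1+s')\rho^2,\qquad r=(1+2\sigma)\rho.
\end{equation*}
The distance $\|\theta+Ax-\theta_*\|$ equals $(1+s)\rho$ at $x=0$, equals $(1-s)\rho$ at $x=n$, and is at least $r$ on $\Lambda$. Also $(1+\sigma)\rho^2\le(1-\sigma)r^2$. Since $r\ge\gamma R^{-\tau}/2$, we have $r^{-1/(2\tau)}<R$ for large $R$. So Proposition~\ref{edge} applies at both sites, and
\begin{align*}
D_\Lambda(0)-D_\Lambda(n)&=\rho^2\big(4s+o(1)\big),\\
-D_\Lambda(0)-D_\Lambda(n)&=\rho^2\big(2s'-2s^2+o(1)\big).
\end{align*}
The first function has the sign of $s$ when $s=\pm\sigma$. The second has the sign of $s'$ when $s'=\pm\sigma$. By the Poincar\'e--Miranda theorem they have a common zero.
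\end{proof}

\subsection{Oscillation between the wells}

\begin{proposition}\label{rabi}
Let $E,\theta$ be given by Lemma~\ref{resonance}. There are a number $\omega\ge\frac12(\eps/C_v)^R$ and nonnegative unit vectors $f,g$ such that
\begin{equation}\label{oscillation}
\big\|e^{-it(H-E)}g-\cos(\omega t)g+i\sin(\omega t)f\big\|\le\kappa_n(1+\omega t)\qquad\text{for all }t\ge0,
\end{equation}
where $\kappa_n\to0$ and $\omega\to0$ along the sequence of Lemma~\ref{return}. Moreover $\|f-\delta_0\|+\|g-\delta_n\|=o(1)$, and
\begin{equation}\label{fg}
f(x)\ge\tfrac12(\eps/C_v)^{|x|}\ \text{ for }|x|<R,\qquad g(x)\le CR^Ce^{-\mu|x-n|}\ \text{ for all }x.
\end{equation}
\end{proposition}

\begin{proof}
For $x\in\{0,n\}$ write $u_x=u_{\Lambda,x}$, $N_x=\|u_x\|^2$ and $\zeta_x=G_\Lambda u_x$. Put
\begin{equation*}
J=\eps^2\langle\Delta\delta_n,G_\Lambda\Delta\delta_0\rangle,\qquad\omega=\frac{J}{\sqrt{N_0N_n}},\qquad f=\frac{u_0}{\sqrt{N_0}},\qquad g=\frac{u_n}{\sqrt{N_n}}.
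\end{equation*}
Since $u_x(x)=1$ and $N_x=1+o(1)$, we have $\|f-\delta_0\|+\|g-\delta_n\|=o(1)$. The bound on $\|G_\Lambda\|_\mu$ gives
\begin{equation}\label{decay}
u_x(y)+\zeta_x(y)\le CR^Ce^{-\mu|y-x|}.
\end{equation}
In particular $J$ and $\langle u_0,u_n\rangle$ tend to $0$ exponentially in $R$.

On $\Lambda$ we have $0<E-V\le C_v$. Keeping one shortest path in Lemma~\ref{basic}(1), we obtain $u_0(x)\ge(\eps/C_v)^{|x|}$ for $|x|<R$, and
\begin{equation}\label{Jlower}
J\ge(\eps/C_v)^R.
\end{equation}
This proves \eqref{fg} and the assertions about $\omega$.

Since $D_\Lambda(0)=0$, evaluating on $\Lambda$, at $0$ and at $n$ gives
\begin{equation*}
(H_{\Lambda'}-E)u_0=J\delta_n,\qquad(H_{\Lambda'}-E)\zeta_n=-u_n+N_n\delta_n+\langle u_0,u_n\rangle\delta_0.
\end{equation*}
Therefore the vector $\tilde f=N_0^{-1/2}(u_0-JN_n^{-1}\zeta_n)$ satisfies
\begin{equation*}
\|(H_{\Lambda'}-E)\tilde f-\omega g\|\le J\langle u_0,u_n\rangle.
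\end{equation*}
A site of $\Lambda'$ with a neighbor outside $\Lambda'$ is at distance more than $(1+\sigma)R-1$ from both wells. We have $e^{-\mu(1+\sigma)}\le\eps^{1+\sigma/2}$. So \eqref{decay} and \eqref{Jlower} give
\begin{equation*}
\|(H-H_{\Lambda'})\tilde f\|\le CR^C\eps^{(1+\sigma/2)R}\le CR^C(C_v\eps^{\sigma/2})^RJ,
\end{equation*}
and $C_v\eps^{\sigma/2}<1$ for small $\eps$.

Define $\tilde g$ in the same way, with $0$ and $n$ exchanged. Then along the sequence,
\begin{equation*}
\omega^{-1}\|(H-E\mp\omega)(\tilde g\pm\tilde f)\|\to0,\qquad\|\tilde f-f\|+\|\tilde g-g\|\to0.
\end{equation*}
Duhamel's formula, applied to $\tilde g+\tilde f$ and $\tilde g-\tilde f$, yields \eqref{oscillation}.
\end{proof}

\section{Supports of eigenfunctions}\label{sec4}
This section is independent of the previous ones. Here $d\ge2$ and $V:\Z^d\to\R$ is arbitrary. A \emph{solution} is a nonzero real function $\psi$ with $(\Delta+V)\psi=0$. Solutions can have very thin supports. For example, when $d=2$ and $V=0$, one solution is $(-1)^{x_1}\mathbf{1}_{\{x_1=x_2\}}$; see also \cite{LZ}. We show that this requires many algebraic coincidences.

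\begin{definition}
Let $k\ge0$ be an integer. The potential $V$ is \emph{$k$-free} if for every finite $F\subset\Z^d$ the field $\Q(V(x):x\in F)$ has transcendence degree at least $|F|-k$ over $\Q$.
\end{definition}

\subsection{Counting zeros}
For finite $F$, let $\partial F$ be the set of sites outside $F$ that have a neighbor in $F$.

\begin{lemma}\label{iso}
Let $V$ be $k$-free and let $\psi$ be a solution with support $S$. Let $F\subset S$ be finite, and let $F^+$ be the set of sites of $S\setminus F$ within distance $2$ of $F$. Then
\begin{equation*}
|\partial F\setminus S|\le3^d(|F^+|+k),\qquad|F|^{1-1/d}\le2\cdot3^d(|F^+|+k).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mathbb{F}$ be the field generated by the numbers $\psi(y)$, $y\in F\cup F^+$. It contains $V(x)=-[\Delta\psi](x)/\psi(x)$ for every $x\in F$. So its transcendence degree is at least $|F|-k$.

At each $z\in\partial F\setminus S$ the equation reads $[\Delta\psi](z)=0$. This is a nontrivial linear relation over $\Q$ among the generators of $\mathbb{F}$. Distinct sites in the same class modulo $3\Z^d$ have no common neighbor, so their relations are independent. Hence the transcendence degree is at most $|F|+|F^+|-3^{-d}|\partial F\setminus S|$. This proves the first inequality.

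By the Loomis--Whitney inequality, at least $|F|^{1-1/d}$ lines in some coordinate direction meet $F$. Each of them contains a point of $\partial F$, and $|\partial F|\le|\partial F\setminus S|+|F^+|$.
\end{proof}

\begin{proposition}\label{density}
There is $c_d>0$, depending only on $d$, with the following property. If $V$ is $k$-free for some $k$, then the support $S$ of every solution satisfies
\begin{equation*}
\liminf_{r\to\infty}\frac{|S\cap[-r,r]^d|}{(2r+1)^d}\ge c_d.
\end{equation*}
Moreover, $S$ contains arbitrarily large cubes.
\end{proposition}

\begin{proof}
The set $S$ is infinite. Otherwise choose $x\in S$ with $x_1$ maximal; the equation at $x+e_1$ gives $\psi(x)=0$.

Let $F_r=S\cap[-r,r]^d$ and $m(r)=|F_r|$, so that $|F_r^+|\le m(r+2)-m(r)$. Since $m(r)\to\infty$, the constant $k$ in Lemma~\ref{iso} can be absorbed for large $r$, and
\begin{equation*}
m(r+2)\ge m(r)+\tfrac14\,3^{-d}m(r)^{1-1/d}.
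\end{equation*}
Hence $m(r+2)^{1/d}\ge m(r)^{1/d}+c$ for large $r$, with $c>0$ depending only on $d$. This gives the density bound.

Lemma~\ref{iso} also gives $|\partial F_r\setminus S|=O(r^{d-1})$. Fix $L$. If $x\in F_{r-L}$ and the cube $x+[-L,L]^d$ is not contained in $S$, then this cube meets $\partial F_r\setminus S$. There are only $O(r^{d-1})$ such $x$, while $m(r-L)$ is of order $r^d$.
\end{proof}

\subsection{The plane}
The next proof uses the propagation of zeros along diagonals, which also underlies the planar unique continuation results of \cite{BLMS,DS}.

\begin{proposition}\label{plane}
Let $d=2$ and let $V$ be $k$-free. Then the supports of any two solutions in $\ell^2(\Z^2)$ intersect.
\end{proposition}

\begin{proof}
Suppose that $\psi$ and $\psi'$ are such solutions, with disjoint supports $S$ and $S'$. Use the coordinates $(s,t)=(x_1+x_2,x_1-x_2)$. The sites are the pairs with $s\equiv t\pmod2$, and the neighbors of $(s,t)$ are $(s\pm1,t\pm1)$. For intervals of integers $I,I'$, we write $I\times I'$ for the set of sites in their product.

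Let $L$ be large. By Proposition~\ref{density}, $S'$ contains such a rectangle with both sides of length $L$, and $\psi$ vanishes on it. Enlarge it to a maximal rectangle $I\times I'$, possibly unbounded, on which $\psi$ vanishes.

Suppose that $a=\max I$ is finite. The equation at a site $(a,t)$ with $t\pm1\in I'$ gives $\psi(a+1,t+1)=-\psi(a+1,t-1)$. Thus $\psi$ alternates in sign and has constant modulus on $\{a+1\}\times I'$. The modulus is nonzero by maximality. Since $\psi\in\ell^2$, the interval $I'$ is finite. The same argument applies to each finite endpoint of $I$ or $I'$, and there is at least one such endpoint because $\psi\neq0$. Therefore $I\times I'$ is finite, and $\psi$ has no zeros in the first layer along any of its four sides.

Now consider the second layer $\{a+2\}\times I'$. For a site $(a+1,t)$ with $t\pm1\in I'$,
\begin{equation*}
V(a+1,t)=-\frac{\psi(a+2,t-1)+\psi(a+2,t+1)}{\psi(a+1,t)}.
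\end{equation*}
The denominators alternate, so sums over consecutive sites telescope. If $\psi(a+2,t')=\psi(a+2,t'')=0$ with $t'<t''$ in $I'$, we get $\sum_{t'<t<t''}V(a+1,t)=0$. Successive pairs of zeros give relations among disjoint sets of values of $V$. Since $V$ is $k$-free, the second layer contains at most $k+1$ zeros.

The frame of width $2$ around $I\times I'$ consists of the two layers on each side and eight corner sites. So it contains at most $4k+12$ zeros of $\psi$, and hence at most $4k+12$ points of $S'$. Lemma~\ref{iso}, applied to $\psi'$ and $F=S'\cap(I\times I')$, gives $|F|^{1/2}\le18(5k+12)$. This is false for large $L$.
\end{proof}

\section{Crossing of eigenvalues}\label{sec5}
In this section $d,b,A$ are as in Theorem~\ref{noeig}, and we write $H_{v,\theta}=H_{v,A,\theta}$. We fix the following data:
\begin{itemize}
\item a real unit vector $\phi\in\ell^2(\Z^d)$ with finite support $Q$;
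\item a number $0<\eta\le\frac1{100}$ with $\eta<\max|\phi|$;
\item a small open ball $U\subset\T^b$, identified with a ball in $\R^b$, such that the sets $U+Ax$, $x\in Q$, are disjoint.
\end{itemize}
Let $\mathcal{N}$ be the set of real $\psi\in\ell^2(\Z^d)$ with $\|\psi-\phi\|\le\eta$, and define
\begin{equation*}
\mathcal{K}=\{v\in C(\T^b,\R):H_{v,\theta}\text{ has an eigenfunction in $\mathcal{N}$ for every }\theta\in U\}.
\end{equation*}

Any two vectors in $\mathcal{N}$ have inner product at least $0.97$. So the eigenvalue in this definition is unique, and we call it $E(v,\theta)$. The set $\mathcal{N}$ is weakly compact and does not contain $0$. Hence having an eigenfunction in $\mathcal{N}$ is a closed condition on $(v,A,\theta)$, and $\mathcal{K}$ is closed.

\begin{lemma}\label{baire}
The potentials for which \eqref{JSprop} fails are covered by countably many sets of the form $\mathcal{K}$.
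\end{lemma}

\begin{proof}
Countably many of the sets $\mathcal{N}$ cover the real unit sphere. For fixed $v$, the phases at which there is an eigenvalue therefore form a countable union of closed sets. If \eqref{JSprop} fails, then by Baire's theorem one of these sets contains a ball $U$. We may take $U$ small, with rational center and radius.
\end{proof}

\subsection{Moving the eigenvalues}
Let $v,v'\in\mathcal{K}$ and $\theta,\theta'\in U$, with eigenfunctions $\psi,\psi'\in\mathcal{N}$. Put $W(x)=v'(\theta'+Ax)-v(\theta+Ax)$. For every $c\in\R$,
\begin{equation*}
\big(E(v',\theta')-E(v,\theta)-c\big)\langle\psi',\psi\rangle=\langle\psi',(W-c)\psi\rangle.
\end{equation*}
Writing $\psi=\phi+(\psi-\phi)$, we get
\begin{equation}\label{lip}
|E(v',\theta')-E(v,\theta)-c|\le2\max_Q|W-c|+\tfrac1{50}\|W-c\|_\infty.
\end{equation}
In particular $E$ is continuous, and it is Lipschitz in $\theta$ when $v\in C^1$. For $s\in\R^M$ we write $|s|_\infty=\max_i|s_i|$.

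\begin{lemma}\label{bump}
Let the balls $B(\theta_i,2h)$, $1\le i\le M$, be disjoint and contained in $U$. Every dense subset of $C(\T^b,\R)$ contains linearly independent functions $w_1,\dots,w_M$ with the following property. If $v$ and $v'=v+\sum_js_jw_j$ both belong to $\mathcal{K}$, then
\begin{align*}
|E(v',\theta)-E(v,\theta)-s_i|&\le|s|_\infty/10&&\text{for }\theta\in B(\theta_i,h),\\
|E(v',\theta)-E(v,\theta)|&\le|s|_\infty/10&&\text{for }\theta\in U\setminus\textstyle\bigcup_jB(\theta_j,2h).
\end{align*}
\end{lemma}

\begin{proof}
The sets $B(\theta_i,2h)+AQ$ are disjoint. Choose a continuous $\chi_i$ with values in $[0,1]$ that vanishes outside the $i$-th of them and equals $1$ on $B(\theta_i,h)+AQ$. Take $w_i$ with $\|w_i-\chi_i\|_\infty\le1/(100M)$. Apply \eqref{lip} with $c=s_i$ in the first case and $c=0$ in the second. In both cases $\max_Q|W-c|\le|s|_\infty/100$ and $\|W-c\|_\infty\le3|s|_\infty$.
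\end{proof}

\subsection{Separation of supports}
We call $v\in\mathcal{K}$ \emph{flexible} if, for every $w$ in some dense subset of $C(\T^b,\R)$, there are nonzero $s_j\to0$ with $v+s_jw\in\mathcal{K}$.

\begin{lemma}\label{rigid}
Let $v\in\mathcal{K}$ be flexible and let $\theta\in U$. Let $P$ be the eigenprojection of $H_{v,\theta}$ for $E=E(v,\theta)$. Then there is $\psi\in\mathcal{N}\cap\operatorname{Ran}P$ such that $P\delta_y$ is a nonzero multiple of $\psi$ whenever $\psi(y)\neq0$.
\end{lemma}

\begin{proof}
We first claim that for every bounded $W:\Z^d\to\R$, the operator $PWP$ has an eigenvector in $\mathcal{N}\cap\operatorname{Ran}P$.

Suppose that $W(x)=w(\theta+Ax)$, with $w$ in the dense subset. Let $\psi_j\in\mathcal{N}$ satisfy $(H_{v,\theta}+s_jW)\psi_j=E_j\psi_j$. Applying $P$ gives
\begin{equation*}
PW\psi_j=\frac{E_j-E}{s_j}P\psi_j,
\end{equation*}
and the quotients are bounded by \eqref{lip}. So any weak limit point of $\psi_j$ lies in $\mathcal{N}\cap\operatorname{Ran}P$ and is an eigenvector of $PWP$. Since the points $\theta+Ax$ are distinct, a general $W$ is a bounded pointwise limit of such potentials. The corresponding operators converge strongly, and another weak limit proves the claim.

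Choose $x$ with $|\phi(x)|>\eta$, so that no vector in $\mathcal{N}$ vanishes at $x$. The claim for $W=\mathbf{1}_{\{x\}}$ gives $\psi\in\mathcal{N}\cap\operatorname{Ran}P$ such that $\psi(x)P\delta_x$ is a multiple of $\psi$. Also $\langle P\delta_x,\psi\rangle=\psi(x)\neq0$. Put $u=\psi/\|\psi\|$. Then $P\mathbf{1}_{\{x\}}P$ is a positive multiple of the projection $\langle u,\cdot\rangle u$.

Now fix any bounded $W$, and let $Y=PWP$, acting on $\operatorname{Ran}P$. Add multiples of $\mathbf{1}_{\{x\}}$ to $W$ and use the claim. We find that $Y+s\langle u,\cdot\rangle u$ has an eigenvector $\psi_s\in\mathcal{N}$ for every $s\in\R$. Its eigenvalue $z(s)$ is unique, and it is continuous in $s$ by weak compactness. We have $\langle u,\psi_s\rangle\ge0.9$, and pairing the eigenvalue equation with $u$ gives $|z(s)-s|\le2\|Y\|$. Hence $z(s)$ takes every real value.

Let $\Pi$ be the projection onto the orthogonal complement of $u$. Then
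\begin{equation*}
\langle u,\psi_s\rangle\,\Pi Yu=(z(s)-\Pi Y\Pi)\,\Pi\psi_s.
\end{equation*}
So the spectral measure of $\Pi Yu$ for $\Pi Y\Pi$ gives mass at most $4h^2$ to $[z-h,z+h]$, for every $z\in\R$ and $h>0$. Such a measure is zero. Thus $Yu$ is a multiple of $u$. Taking $W=\mathbf{1}_{\{y\}}$ and using $\langle P\delta_y,\psi\rangle=\psi(y)$ completes the proof.
\end{proof}

\begin{corollary}\label{disjoint}
Let $v\in\mathcal{K}$ be flexible, $\theta\in\T^b$ and $E\in\R$. Suppose that $n_1,\dots,n_M$ are distinct sites with $\theta+An_i\in U$ and $E(v,\theta+An_i)=E$ for all $i$. Then $H_{v,\theta}$ has $M$ real eigenfunctions with eigenvalue $E$ and pairwise disjoint supports.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{rigid} at the phase $\theta+An_i$ and translate by $n_i$. This gives an eigenfunction $\psi_i$ of $H_{v,\theta}$ within $\eta$ of $\phi(\cdot-n_i)$. If $P$ is the eigenprojection of $H_{v,\theta}$ for $E$, then $P\delta_y$ is a nonzero multiple of $\psi_i$ for every $y$ in the support of $\psi_i$. By the choice of $U$, the sets $n_i+Q$ are disjoint. So no two of the $\psi_i$ are proportional, and no site lies in two of the supports.
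\end{proof}

\section{Proof of the main theorems}

\subsection{Logarithmic lower bounds}
Let $n_j$ run through the sequence of Lemma~\ref{return}, and let $\theta_j,\omega_j,f_j,g_j$ be given by Proposition~\ref{rabi}. Put $H_j=H_{\lambda v,A,\theta_j}$ and $t_j=\pi/(2\lambda\omega_j)$. Then $t_j\to\infty$ and $t_j\le(C_v\lambda)^{|n_j|}$. The matrix $e^{-itH_j}$ is symmetric and $f_j,g_j$ are real. So \eqref{oscillation} gives, for all $x\in\Z^d$ and $t\ge0$,
\begin{equation}\label{amplitude}
|\langle g_j,e^{-itH_j}\delta_x\rangle|\ge f_j(x)\Big|\sin\frac{\pi t}{2t_j}\Big|-\kappa_{n_j}\Big(1+\frac{\pi t}{2t_j}\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{logthm}]
Take $x=0$ in \eqref{amplitude}. Replacing $g_j$ by $\delta_{n_j}$ and $f_j(0)$ by $1$ makes an error that is small for large $\lambda$, uniformly in $j$ and $t$. At $t=t_j$ this gives \eqref{transfer} for large $j$. Since
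\begin{equation}\label{abel}
\frac2T\int_0^\infty e^{-2t/T}\sin^2\frac{\pi t}{2T}\,\mathrm{d}t=\frac{\pi^2}{2(4+\pi^2)}>\frac13,
\end{equation}
the Abel average of $|\langle\delta_{n_j},e^{-itH_j}\delta_0\rangle|^2$ at $T=t_j$ is at least $\frac13$. This proves \eqref{logbound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{genericthm}]
Let $P_\theta(t,L)=\sum_{|y|>L}|\langle\delta_y,e^{-itH_{\lambda v,A,\theta}}\delta_0\rangle|^2$, and let $\widetilde P_\theta(T,L)$ be its Abel average in $t$. Put $c=1/(2\ln(C_v\lambda))$. For $k\ge1$, let $\mathcal{U}_k$ be the set of $\theta$ such that
\begin{equation*}
\min\big\{P_\theta(t,c\ln t),\,\widetilde P_\theta(t,c\ln t)\big\}>k/\varphi(t)\qquad\text{for some }t>k.
\end{equation*}
This set is open, and every $\theta\in\bigcap_k\mathcal{U}_k$ satisfies the conclusion. It remains to show that $\mathcal{U}_k$ is dense.

Fix $x\in\Z^d$. The evolution of $\delta_0$ at the phase $\theta_j+Ax$ is a translate of $e^{-itH_j}\delta_x$. By \eqref{fg}, $f_j(x)$ is bounded below as $j\to\infty$, and the mass of $g_j$ on $\{y:|y-x|\le|n_j|/2\}$ tends to $0$. Also $c\ln t_j\le|n_j|/2$. By \eqref{amplitude} and \eqref{abel}, both $P_{\theta_j+Ax}(t_j,c\ln t_j)$ and $\widetilde P_{\theta_j+Ax}(t_j,c\ln t_j)$ are therefore bounded below as $j\to\infty$. Hence $\theta_j+Ax\in\mathcal{U}_k$ for large $j$. Since $\theta_j\to\theta_*$, the closure of $\mathcal{U}_k$ contains the dense set $\theta_*+A\Z^d$.
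\end{proof}

\subsection{Generic potentials}

\begin{proof}[Proof of Theorem~\ref{noeig}(1)]
By Lemma~\ref{baire}, it suffices to show that each closed set $\mathcal{K}\cap\mathcal{B}$ has empty interior in $\mathcal{B}$. Suppose that it contains a nonempty open set $\mathcal{O}$. Every $v\in\mathcal{O}$ is flexible. Fix an integer $M>1/c_d$.

Let $\mathcal{D}$ be a countable dense subset of $\mathcal{B}$, and let $\mathbb{F}$ be the countable field generated by all $w(Ax)$ with $w\in\mathcal{D}$ and $x\in\Z^d$. For finite $F\subset\Z^d$, the map $v\mapsto(v(Ax))_{x\in F}$ from $\mathcal{B}$ to $\R^F$ is linear, continuous and onto, hence open. So a nonzero polynomial over $\mathbb{F}$ in these values vanishes only on a closed nowhere dense subset of $\mathcal{B}$. By Baire's theorem there is $v_0\in\mathcal{O}$ whose values $v_0(Ax)$, $x\in\Z^d$, are algebraically independent over $\mathbb{F}$.

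The continuous function $E(v_0,\cdot)$ takes some value $E$ at infinitely many points of $U$. Indeed, if it is not constant, an intermediate level set disconnects $U$, and a finite set cannot do so because $b\ge2$. Choose $M$ such points $\theta_1,\dots,\theta_M$. Take $h$ small, and let $w_1,\dots,w_M\in\mathcal{D}$ be given by Lemma~\ref{bump}. Choose $s_*>0$ such that
\begin{equation*}
v_s\coloneqq v_0+\sum_is_iw_i\in\mathcal{O}\qquad\text{for }|s|_\infty\le s_*.
\end{equation*}
Since $A\Z^d$ is dense, there are sites $n_i$ with $An_i\in B(\theta_i,h)$ and $|E(v_0,An_i)-E|\le s_*/2$. By Lemma~\ref{bump}, the continuous map
\begin{equation*}
s\longmapsto\big(s_i-E(v_s,An_i)+E\big)_{1\le i\le M}
\end{equation*}
sends the cube $|s|_\infty\le s_*$ into itself. Let $s$ be a fixed point, given by Brouwer's theorem. Then $E(v_s,An_i)=E$ for all $i$.

Put $V(x)=v_s(Ax)-E$. By Corollary~\ref{disjoint}, the equation $(\Delta+V)\psi=0$ has $M$ solutions with pairwise disjoint supports. On the other hand, $v_0(Ax)\in\mathbb{F}(s_1,\dots,s_M,E,V(x))$ for every $x$, so $V$ is $(M+1)$-free. By Proposition~\ref{density}, each of the $M$ supports has lower density at least $c_d$. This contradicts $Mc_d>1$.
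\end{proof}

\subsection{Almost every potential}
Let $\mathbb{P}$ be nondegenerate. Any finitely many Fourier coefficients have a joint density when the others are fixed. We use the following consequence of Fubini's theorem. Let $\mathcal{W}$ be a finite dimensional space of trigonometric polynomials. If a Borel set meets every coset $v+\mathcal{W}$ in a Lebesgue null set, then it is $\mathbb{P}$-null.

\begin{lemma}\label{free}
For $\mathbb{P}$-almost every $v$, the potential $x\mapsto v(\theta+Ax)-E$ is $(b+1)$-free for all $\theta\in\T^b$ and all $E\in\R$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for $v$. Then for some $\theta$, $E$ and finite $F$, the point $(v(\theta+Ax)-E)_{x\in F}$ lies in an algebraic set $Z\subset\R^F$ that is defined over $\Q$ and has dimension at most $|F|-b-2$. There are countably many pairs $(F,Z)$, so we fix one. The set $Z$ is a finite union of smooth manifolds.

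Since the points $\theta+Ax$ are distinct, we can cover $\T^b$ by finitely many closed balls, on each of which some $|F|$ trigonometric polynomials $w_i$ have an invertible matrix $(w_i(\theta+Ax))_{i,x}$. Fix such a ball and a coset $\{v+\sum_is_iw_i\}$. The exceptional $s\in\R^{|F|}$ lie in the image of a $C^1$ map of $(\theta,E,z)$ with $z\in Z$. The domain has dimension at most $|F|-1$, so the image is null.
\end{proof}

\begin{lemma}\label{cross}
For $\mathbb{P}$-almost every $v\in\mathcal{K}$, there are $\theta\in U$ and $n\neq0$ with $\theta+An\in U$ and $E(v,\theta+An)=E(v,\theta)$.
\end{lemma}

\begin{proof}
Fix disjoint balls $B(\theta_1,4h)$ and $B(\theta_2,4h)$ in $U$. Since $b\ge2$, there is a circle $\Gamma\subset\R^b$ of radius $3h$ centered at $0$.

Suppose that the conclusion fails for $v\in\mathcal{K}$. For $\beta\in\R^b$, consider the function $E(v,\cdot+\beta)-E(v,\cdot)$ on the convex set $U\cap(U-\beta)$. It has no zero when $\beta$ is a lift of some $An$ with $n\neq0$. Such $\beta$ are dense, so for no $\beta$ does it take both signs. Let $\Gamma_+$ and $\Gamma_-$ be the sets of $\beta\in\Gamma$ for which it is nonnegative and nonpositive, respectively. These sets are closed, they cover $\Gamma$, and $\Gamma_-=-\Gamma_+$. Since $\Gamma$ is connected, they intersect. Thus $v$ belongs to the closed set
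\begin{equation*}
\mathcal{K}'=\{v\in\mathcal{K}:\text{for some }\beta\in\Gamma,\ E(v,\theta_i+\beta)=E(v,\theta_i)\text{ for }i=1,2\}.
\end{equation*}

We show that $\mathbb{P}(\mathcal{K}')=0$. Let $w_1,w_2$ be trigonometric polynomials given by Lemma~\ref{bump}. Fix $v\in C^1$ and put $v_s=v+s_1w_1+s_2w_2$, with $s$ in a bounded set. Suppose that $v_s,v_{s'}\in\mathcal{K}'$, with corresponding vectors $\beta,\beta'$. Then
\begin{align*}
E(v_s,\theta_i)-E(v_{s'},\theta_i)={}&\big[E(v_s,\theta_i+\beta)-E(v_{s'},\theta_i+\beta)\big]\\
&+\big[E(v_{s'},\theta_i+\beta)-E(v_{s'},\theta_i+\beta')\big].
\end{align*}
Apply Lemma~\ref{bump} to the left side and to the first bracket, and \eqref{lip} to the second bracket. We get $|s_i-s_i'|\le|s-s'|_\infty/5+C\|\beta-\beta'\|$ for $i=1,2$. So the set of such $s$ is a Lipschitz image of a subset of $\Gamma$, and it has area zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{noeig}(2)]
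By Lemma~\ref{baire}, it suffices to show that $\mathbb{P}(\mathcal{K})=0$. Let $w\neq0$ be a trigonometric polynomial with rational coefficients. The potentials $v$ that are isolated points of $\mathcal{K}\cap(v+\R w)$ form a Borel set. It meets each line parallel to $w$ in a countable set, so it is null. Hence almost every $v\in\mathcal{K}$ is flexible.

If $\mathbb{P}(\mathcal{K})>0$, choose a flexible $v\in\mathcal{K}$ that satisfies the conclusions of Lemmas~\ref{free} and~\ref{cross}. Corollary~\ref{disjoint} gives two $\ell^2$ solutions with disjoint supports for a $(b+1)$-free potential on $\Z^2$. This contradicts Proposition~\ref{plane}.
\end{proof}

\subsection{Application to the Bourgain--Goldstein--Schlag model}
We use two published results.

\begin{theorem}[\cite{BGS}]\label{BGSloc}
Let $v$ be real analytic on $\T^2$ and nonconstant on every horizontal and every vertical circle. For every $\kappa>0$ there is $\lambda_0$ such that, for every $\lambda>\lambda_0$ and all $(\alpha_1,\alpha_2)\in\T^2$ outside a set of measure less than $\kappa$, the operator $H_{\lambda v,A,0}$ with $A=\operatorname{diag}(\alpha_1,\alpha_2)$ has Anderson localization.
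\end{theorem}

\begin{theorem}[\cite{S}]\label{simon}
Consider a complete metric space of self-adjoint operators on a separable Hilbert space, in which convergence implies strong resolvent convergence. Then the operators with no absolutely continuous spectrum form a $G_\delta$ set.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{BGSthm}]
If $\alpha_1$ and $\alpha_2$ are irrational, then $n\mapsto An$ is injective with dense range. Lemma~\ref{free}, for any one such $A$, shows that almost every $v$ is nonconstant on every horizontal and vertical circle. So Theorem~\ref{BGSloc} applies to almost every $v$.

For each $\lambda>0$, the law of $\lambda v$ is nondegenerate. The set of $(v,\lambda,A)$ for which \eqref{JSprop} fails for $\lambda v$ is Borel, by the proof of Lemma~\ref{baire}. By Theorem~\ref{noeig}(2) and Fubini's theorem, for almost every $v$, property \eqref{JSprop} holds for $\lambda v$ for almost every $(\lambda,\alpha_1,\alpha_2)$.

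Fix $v,\lambda,A$ for which both \eqref{JSprop} and the conclusion of Theorem~\ref{BGSloc} hold. By translation, Anderson localization holds on the dense set of phases $A\Z^2$. By Theorem~\ref{simon}, the phases with no absolutely continuous spectrum then form a dense $G_\delta$ set. On its intersection with the set in \eqref{JSprop}, the spectrum is purely singular continuous.
\end{proof}

\end{document}
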